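\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[Blow-ups and global solutions in the Alt-Phillips problem]{Classification of blow-ups and global solutions\\ in the Alt-Phillips problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the global solutions of the Alt-Phillips problem in every dimension, for $\gamma\in\left(1,\frac43\right]$. We first prove that every singular cone is a multiple of $\dist(x,S)^{2/(2-\gamma)}$ for some linear subspace $S$. The proof uses the convexity of the cones to produce unstable directions, and counts these against the spherical harmonics of low degree. It follows that the convergence to the blow-up is polynomial at every singular point, and that each stratum of the singular set is locally contained in a $C^{1,\alpha}$ manifold.

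We then determine all the non-homogeneous global solutions. Apart from cylindrical extensions and one-dimensional profiles, they form two families, which have the same symmetries and the same number of parameters as the ellipsoids and the paraboloids of the obstacle problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The global solutions of the obstacle problem are completely known. The homogeneous ones are half-space solutions or quadratic polynomials \cite{Caf}, and this fact underlies the whole theory of the singular set. The others have as contact set an ellipsoid, a paraboloid, a half-space or a cylinder over one of these, whenever that set has interior points. This second classification began with Dive \cite{Dive}, continued in \cite{Sakai,ESW}, and was completed by Eberle-Figalli-Weiss \cite{EFW}.

In this paper we prove the analogues of both classifications, in every dimension and for $\gamma\in\left(1,\frac43\right]$, for the Alt-Phillips functional \cite{AP}
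$$
\mathcal{J}_\gamma(u):=\int\big(|\nabla u|^2+u^\gamma\big)\,dx,\qquad u\ge0 .
$$

\medskip

We always assume that $\gamma\in(1,2)$. Then $\mathcal J_\gamma$ is convex, and its minimizers are the non-negative solutions of
\begin{equation}\label{eq:AP}
\Delta u=f(u),\qquad f(s):=\frac\gamma2 s^{\gamma-1}.
\end{equation}
The equation is invariant under the rescalings
$$
u_{x_0,r}(x):=\frac{u(x_0+rx)}{r^\beta},\qquad u_r:=u_{0,r},\qquad\text{where}\quad \beta:=\frac{2}{2-\gamma}>2 .
$$
We call \emph{cone} a non-trivial $\beta$-homogeneous solution in $\R^d$. By \cite{Weiss}, the blow-ups at a free boundary point $x_0\in\partial\{u>0\}$ are cones. If one of them is a \emph{flat} cone $c(x\cdot\nu)_+^\beta$, then the free boundary is smooth near $x_0$ \cite{AP,DS,RR}. The other cones, and the other free boundary points, are called \emph{singular}.

In dimension $d=2$ the singular cones solve an ODE, and they were classified in \cite{BBLT}. In higher dimensions one knows that they are convex and vanish exactly on a linear subspace \cite{AP,Bon}. Savin-Yu \cite{SY} showed that, as $\gamma\to1$, cones can accumulate only at those quadratic solutions of the obstacle problem which are radial in a subspace. More recently, Carducci-Tortone \cite{CT} developed a theory that avoids the classification of the cones. They obtain uniqueness of the blow-up, with a logarithmic rate, for $d\le4$ and, in every dimension, for $\gamma\le\frac32$. They also construct non-radial cones by bifurcation, for larger values of $\gamma$. For rigidity results in the non-convex range $\gamma<1$ we refer to \cite{FR}.

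\subsection{Classification of the blow-ups}
Set $\lambda_n(\mu):=\mu(\mu+n-2)$. Following \cite{CT}, we call \emph{parabola cones} the rotations of
\begin{equation}\label{eq:parabola}
b_\ell(y,z):=c_\ell|y|^\beta,\qquad (y,z)\in\R^{d-\ell}\times\R^\ell,\qquad c_\ell^{\gamma-2}=\frac2\gamma\lambda_{d-\ell}(\beta),
\end{equation}
for $\ell=0,\dots,d-1$. Our first result says that there are no other singular cones.

\begin{theorem}\label{t:cones}
Let $d\ge2$.
\begin{itemize}
\item[(i)] If $\gamma\in\left(1,\frac43\right]$, then every cone is either flat or a parabola cone.
\item[(ii)] If $\gamma\in\left(1,\frac32\right]$, then every cone satisfying $b(-x)=b(x)$ is a parabola cone.
\end{itemize}
\end{theorem}

As far as we know, the singular cones had not been determined for any $\gamma\in(1,2)$ in any dimension $d\ge3$. Some restriction on $\gamma$ is necessary. Indeed, for $\gamma>\frac{14}9$ there are non-radial planar cones with three-fold symmetry (see \cite{BBLT} and \cite[Section 1.5]{CT}), so that (i) fails in every dimension. The endpoint $\gamma=\frac43$ is the exponent that appears in the study of the Grad-Mercier equation \cite{CFR}.

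\subsection{The singular set}
For a solution $u$, let $\Sigma_\ell(u)$ be the set of points at which the blow-up is a rotation of $b_\ell$. Combining Theorem \ref{t:cones} with the analysis of the parabola cones in \cite{CT}, we obtain the following description of the singular set.

\begin{corollary}\label{c:singular}
Let $d\ge2$, $\gamma\in\left(1,\frac43\right]$, and let $u$ be a solution of \eqref{eq:AP} in $B_1$. There is $\alpha=\alpha(d,\gamma)>0$ such that the following holds. For every singular point $x_0$ there is a linear subspace $S_{x_0}$, of dimension $\ell\le d-1$, such that
$$
u(x_0+x)=c_\ell\dist(x,S_{x_0})^\beta+O(|x|^{\beta+\alpha}).
$$
Moreover, each $\Sigma_\ell(u)$ is locally contained in an $\ell$-dimensional manifold of class $C^{1,\alpha}$.
\end{corollary}

Thus, in this range, the logarithmic moduli of \cite[Theorem 1.1 and Corollary 1.2]{CT} can always be replaced by powers. The same is not true for the obstacle problem, where the convergence at points of the lower strata may be slower than any power \cite{FS}.

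\subsection{Global solutions}
Let $b=b_\ell$, with $\ell\in\{0,1\}$ and $n:=d-\ell\ge2$. We define $\mu_k>0$ by
\begin{equation}\label{eq:mu-k}
\lambda_n(\mu_k)=(\gamma-1)\lambda_n(\beta)+\lambda_n(k),\qquad k=0,1,2,\dots
\end{equation}
We denote by $\VV_b$ the space spanned by the functions $|y|^{\mu_k-k}H(y)$, where $H$ is a harmonic polynomial which is homogeneous of degree $k\le2$, together with $z|y|^{\mu_0}$ when $\ell=1$. These are the Jacobi fields of $b$ that grow more slowly than $b$. Let $\Pi$ be the orthogonal projection of $L^2(B_1)$ onto $\VV_b$.

The next theorem associates a global solution to every small element of $\VV_b$.

\begin{theorem}\label{t:existence}
Let $\gamma\in\left(1,\frac43\right]$, and let either $b=b_0$ and $d\ge2$, or $b=b_1$ and $d\ge3$. There are $\eps,\delta>0$ such that, for every $\psi\in\VV_b$ with $\|\psi\|_{L^2(B_1)}\le\eps$, there is exactly one global solution $u=U_\psi$ satisfying
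\begin{equation}\label{eq:chart}
\lim_{R\to\infty}u_R=b,\qquad \sup_{R\ge1}\|u_R-b\|_{L^\infty(B_4)}\le\delta\qquad\text{and}\qquad\Pi(u-b)=\psi .
\end{equation}
\end{theorem}

We say that a global solution $u$ is \emph{irreducible} if $\partial_eu\not\equiv0$ for every $e\neq0$. Every non-trivial global solution is a cylindrical extension of an irreducible one, and in one dimension the solutions are found from the first integral $(u')^2-u^\gamma$. The classification is therefore completed by the following theorem, in which no assumption is made on the growth or on the contact set.

\begin{theorem}\label{t:global}
Let $d\ge2$, $\gamma\in\left(1,\frac43\right]$, and let $u$ be an irreducible global solution of \eqref{eq:AP}. After a rigid motion and a rescaling $u\mapsto u_R$, exactly one of the following holds.
\begin{itemize}
\item[(i)] Ellipsoidal solutions: $u=U_\psi$, with $b=b_0$ and
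$$\psi=t|x|^{\mu_0}+|x|^{\mu_2-2}\sum_{i=1}^d a_ix_i^2,\qquad \sum_{i=1}^d a_i=0 .$$
The function $u$ is even in each variable and tends to $+\infty$ at infinity.
\item[(ii)] Paraboloidal solutions: $d\ge3$ and $u=U_\psi$, with $b=b_1$ and
$$\psi=(t+\tau z)|y|^{\mu_0}+|y|^{\mu_2-2}\sum_{i=1}^{d-1} a_iy_i^2,\qquad \sum_{i=1}^{d-1} a_i=0,\quad\tau>0 .$$
\item[(iii)] The planar parabolic solution: $d=2$ and $u=U_\ast$, where $U_\ast$ is a fixed irreducible solution with blow-down $b_1$.
\end{itemize}
In cases (ii) and (iii), $u$ is even in each $y_i$ and non-decreasing in $z$, and $\{u=0\}=\{z\le\varphi(y)\}$ for a smooth concave function $\varphi:\R^{d-1}\to\R$.
\end{theorem}

We have $\dim\VV_{b_0}=\frac{d(d+3)}2$, which is the dimension of the space of ellipsoids in $\R^d$. Likewise, $\dim\VV_{b_1}=\frac{d(d+1)}2$ is the dimension of the space of paraboloids whose axis has a given direction. There is one notable difference with \cite{EFW}. In the obstacle problem the shape of the ellipsoid is encoded in the blow-down. Here all the ellipsoidal solutions have the same blow-down, and their shape appears only in a term of lower order.

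\subsection{Strategy of the proof}\label{sub:strategy}

\subsubsection{The cones}
It is enough to consider a cone $B$ which is positive away from the origin. Its trace solves $\Delta_\theta B+\lambda_d(\beta)B=f(B)$ on the sphere. Rigidity theorems for such equations, like those of \cite{BVV}, concern the regime in which the constant solution is stable under perturbations of zero mean. Here the spherical harmonics of degree one and two are unstable for every $\gamma\in(1,2)$, and we proceed differently, gaining symmetry in three steps.

First, we show that $B$ is even. The equation for $\rho:=B^{1/\beta}$ is quadratic, so the odd part of $\rho$ solves \emph{exactly} the equation linearized at the even part of $\rho$. The even part is a norm, and its convexity makes all linear functions strictly unstable. A non-trivial odd part would then give $d+1$ odd directions of non-positive energy, while for $\beta\le3$ there is room only for $d$.

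Next, we choose coordinates that diagonalize the second moments of $B$. The difference between $B$ and its reflection across a coordinate hyperplane contains no spherical harmonic of degree less than four, and for $\beta\le4$ it must vanish.

Finally, the rotational derivative $x_i\partial_jB-x_j\partial_iB$ is a Jacobi field with the symmetries of $x_ix_j$. The strict concavity of $f$ gives a strictly unstable direction with the same symmetries, and there is no room for both. This is the only step that fails for the obstacle problem.

The comparison with the spectrum of $\Delta_\theta$ is in the spirit of the proof of translationality in \cite[Section 7.3]{CT}. Coordinate functions have been used as unstable directions for minimal hypersurfaces of the sphere, see \cite{Per}.

\subsubsection{The global solutions}
Once the cones are known, we study differences and derivatives of global solutions by means of a three-ball inequality, which goes back to Simon \cite{Sim}. Counting the Jacobi fields of degree at most $\beta-1$, we find that the blow-down of an irreducible solution is $b_0$ or $b_1$. In the second case the solution is monotone, by a variant of the directional monotonicity argument of Caffarelli \cite{Caf}.

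The solutions are then parametrized by the slowly growing Jacobi fields; see \cite{Chan} for a related construction of minimal hypersurfaces. The case $d=2$, $b=b_1$ is different, because the leading term of $u-b$ has the same homogeneity as $b$. There we match two solutions by a topological argument, using the scale as one of the parameters.

\subsubsection{Extra comments}
We do not reach the optimal range of exponents. By Remark \ref{r:range}, $\frac43$ is not the true threshold, and we do not know whether Theorem \ref{t:cones} (i) holds up to $\gamma=\frac{14}9$ when $d\ge3$. The uniqueness of blow-ups for all $\gamma\in(1,2)$ and all $d$, left open in \cite{CT}, is not settled here either.

\subsection{Structure of the paper}
Section \ref{s:prelim} lists the known results that we use. In Section \ref{s:cones} we prove that positive cones are radial. Section \ref{s:linear} contains the linear theory at the parabola cones. In Section \ref{s:global} we study the behavior of global solutions at infinity and construct the solutions $U_\psi$, while Section \ref{s:planar} deals with $U_\ast$. The results stated above are deduced in Section \ref{s:final}.

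\section{Preliminaries}\label{s:prelim}

\subsection{Notations and conventions}
\begin{itemize}
\item A \emph{solution} is a non-negative $C^2$ function satisfying \eqref{eq:AP}. It is \emph{global} if it is defined in $\R^d$. Convergence of solutions is always locally uniform.
\item We write $\lambda(\mu):=\lambda_d(\mu)$. If $v$ is $\mu$-homogeneous, then $\Delta v=\Delta_\theta v+\lambda(\mu)v$ on $\partial B_1$.
\item $\HH_k$ is the space of harmonic polynomials that are homogeneous of degree $k$.
\item We write $\partial_eu:=e\cdot\nabla u$ for every $e\in\R^d$, not necessarily of unit length.
\item We set $\|v\|_r^2:=r^{-d}\int_{B_r}v^2\,dx$, so that $\|v(s\,\cdot)\|_r=\|v\|_{rs}$.
\end{itemize}

\subsection{Solutions of the Alt-Phillips problem}
Since $f$ is increasing, $(u-u')_+$ is subharmonic for any two solutions $u,u'$. Hence the comparison principle holds, and the Dirichlet problem in a ball has a unique solution for every non-negative continuous datum. Comparing with $b_0(\cdot-x_0)$, we get the non-degeneracy estimate
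\begin{equation}\label{eq:nondeg}
\sup_{B_r(x_0)}u\ge c_0r^\beta\qquad\text{for every }x_0\in\overline{\{u>0\}} .
\end{equation}
We also use the Harnack inequality of \cite{AP} (see also \cite{WY}): if $u$ is a solution in $B_{2r}$, then
\begin{equation}\label{eq:harnack}
\sup_{B_r}u\le C\big(u(0)+r^\beta\big),\qquad C=C(d,\gamma).
\end{equation}
By the Schauder estimates, locally bounded families of solutions are compact in $C^2_\loc$.

\subsection{Weiss' energy and cones}
Let $W(u):=\int_{B_1}(|\nabla u|^2+u^\gamma)-\beta\int_{\partial B_1}u^2$. By \cite{Weiss}, the function $r\mapsto W(u_{x_0,r})$ is non-decreasing, and it is constant only if $u(x_0+\cdot)$ is $\beta$-homogeneous. Together with \eqref{eq:nondeg} and \eqref{eq:harnack}, this shows that blow-ups at free boundary points are cones. The same holds for the \emph{blow-downs} of a non-trivial global solution, that is, the limits of $u_R$ along sequences $R\to\infty$.

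The following result is due to \cite{AP,Bon}; see \cite[Propositions 2.7 and 2.8]{CT}.

\begin{proposition}\label{p:convex}
Every global solution with non-empty free boundary is convex. Every cone that is not flat has the form $b(y,z)=B(y)$ after a rotation, where $B$ is a cone in $\R^n$, $1\le n\le d$, with $B>0$ in $\R^n\setminus\{0\}$.
\end{proposition}

The next result is used only for Corollary \ref{c:singular}. It is contained in \cite[Theorem 1.4]{CT}, since the resonant exponents in that theorem are all at least $\frac{14}9$.

\begin{proposition}\label{p:CT}
Let $\gamma\in\left(1,\frac{14}9\right)$. There is $\alpha_0=\alpha_0(d,\gamma)>0$ such that, if a parabola cone $b$ is a blow-up of a solution $u$ at $x_0$, then $\|u_{x_0,r}-b\|_{L^\infty(B_1)}=O(r^{\alpha_0})$ as $r\to0$.
\end{proposition}

\section{Rigidity of the positive cones}\label{s:cones}

In this section $B$ is a cone in $\R^d$, $d\ge2$, with $B>0$ in $\R^d\setminus\{0\}$. In particular $B$ is convex, and smooth away from the origin. Notice that $\gamma\le\frac43$ means $\beta\le3$, and $\gamma\le\frac32$ means $\beta\le4$.

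\begin{proposition}\label{p:positive}
Suppose that $\beta\le3$, or that $\beta\le4$ and $B$ is even. Then $B=b_0$.
\end{proposition}

Given a function $q$ which is smooth and $(-2)$-homogeneous in $\R^d\setminus\{0\}$, we set
$$
\mathcal Q_q(\phi):=\int_{\partial B_1}\Big(|\nabla_\theta\phi|^2-\lambda(\beta)\phi^2+q\phi^2\Big).
$$
If $\phi$ is $\beta$-homogeneous and smooth away from the origin, then $\mathcal Q_q(\phi)=\int_{\partial B_1}\phi(-\Delta+q)\phi$. Expanding in spherical harmonics, we also see that for every integer $k\ge\beta$
\begin{equation}\label{eq:count}
q>0,\quad \phi\not\equiv0,\quad\phi\perp\HH_0\oplus\dots\oplus\HH_{k-1}\qquad\Longrightarrow\qquad\mathcal Q_q(\phi)>0 .
\end{equation}

\subsection{Central symmetry}

\begin{lemma}\label{l:even}
If $\beta\le3$, then $B(-x)=B(x)$.
\end{lemma}

\begin{proof}
Set $m:=\beta-1>1$ and $\rho:=B^{1/\beta}$. The function $\rho$ is $1$-homogeneous, non-negative and has convex sublevel sets, so it is convex. In $\R^d\setminus\{0\}$ it solves
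\begin{equation}\label{eq:rho}
\rho\Delta\rho+m|\nabla\rho|^2=\frac{\gamma}{2\beta}.
\end{equation}
We define
$$
\sigma(x):=\rho(x)+\rho(-x)\qquad\text{and}\qquad\zeta(x):=\rho(x)-\rho(-x).
$$

\noindent\textit{Step 1: the equation for $\zeta$.}
Subtracting from \eqref{eq:rho} the same equation for $\rho(-x)$, we get
\begin{equation}\label{eq:zeta}
\sigma\Delta\zeta+2m\nabla\sigma\cdot\nabla\zeta+\zeta\Delta\sigma=0 .
\end{equation}
Consider the potential
\begin{equation}\label{eq:q}
q:=\frac{\Delta(\sigma^m)}{\sigma^m}-\frac{\Delta\sigma}{\sigma}=(m-1)\left(\frac{\Delta\sigma}{\sigma}+m\frac{|\nabla\sigma|^2}{\sigma^2}\right).
\end{equation}
It is positive, because $\sigma$ is convex and $x\cdot\nabla\sigma=\sigma>0$. For every smooth $\varphi$ we have
\begin{equation}\label{eq:conj}
(-\Delta+q)(\sigma^m\varphi)=-\sigma^{m-1}\big(\sigma\Delta\varphi+2m\nabla\sigma\cdot\nabla\varphi+\varphi\Delta\sigma\big).
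\end{equation}
By \eqref{eq:zeta}, the $\beta$-homogeneous function $\sigma^m\zeta$ belongs to the kernel of the form $\mathcal Q_q$.

\smallskip
\noindent\textit{Step 2: linear functions are unstable.}
For $e\neq0$, the function $\phi_e:=\sigma^m\,(x\cdot e)$ is odd and $\beta$-homogeneous. By \eqref{eq:conj} and the divergence theorem,
\begin{align*}
\mathcal Q_q(\phi_e)&=-\int_{\partial B_1}(x\cdot e)\,\partial_e(\sigma^{2m})-\int_{\partial B_1}(x\cdot e)^2\sigma^{2m-1}\Delta\sigma\\
&\le-\int_{B_1}\partial_{ee}(\sigma^{2m})<0 .
\end{align*}
In the last inequality we used that $\sigma^{2m}$ is convex, of class $C^2$, and that $\partial_{ee}(\sigma^{2m})>0$ at the point $e$.

\smallskip
\noindent\textit{Step 3: conclusion.}
Suppose that $\zeta\not\equiv0$. By Steps 1 and 2, the functions $\sigma^m\zeta$ and $\phi_e$, $e\in\R^d$, span a space of odd functions of dimension $d+1$, on which $\mathcal Q_q\le0$. Since $\dim\HH_1=d$, this space contains some $\phi\not\equiv0$ orthogonal to $\HH_1$. Being odd, $\phi$ is also orthogonal to $\HH_0$ and $\HH_2$. This contradicts \eqref{eq:count} with $k=3$.
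\end{proof}

\subsection{Reflection symmetries}

\begin{lemma}\label{l:reflections}
Let $\beta\le4$ and let $B$ be even. Then, after a rotation, $B$ is even in each variable.
\end{lemma}

\begin{proof}
We choose coordinates such that $\int_{\partial B_1}B\,x_ix_j=0$ for $i\ne j$. Fix $i$, let $\widetilde B$ be the reflection of $B$ across $\{x_i=0\}$, and set $v:=B-\widetilde B$.

Since $v$ is even, it is orthogonal on $\partial B_1$ to $\HH_1$ and $\HH_3$. Since it is odd in $x_i$, it is orthogonal to the constants and to all quadratic monomials, except possibly $x_ix_j$ with $j\ne i$. It is orthogonal to these as well, by the choice of the coordinates. Therefore
$$
\int_{\partial B_1}(B-\widetilde B)\big(f(B)-f(\widetilde B)\big)=\int_{\partial B_1}\Big(\lambda(\beta)v^2-|\nabla_\theta v|^2\Big)\le\big(\lambda(\beta)-\lambda(4)\big)\int_{\partial B_1}v^2\le0 .
$$
As $f$ is strictly increasing, we get $B=\widetilde B$.
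\end{proof}

\subsection{Rotational symmetry}

\begin{lemma}\label{l:rotations}
Let $\beta\le4$ and let $B$ be even in each variable. Then $B$ is radial.
\end{lemma}

\begin{proof}
Let $q:=f'(B)>0$. In the half-space $\{x_i>0\}$, the function $\partial_iB$ is non-negative by convexity and symmetry, is positive at $e_i$, and solves $\Delta\partial_iB=q\,\partial_iB$. Hence it is positive there, and $\sgn\partial_iB=\sgn x_i$.

Fix $i\neq j$. Let $\mathcal C\subset H^1(\partial B_1)$ be the space of functions that are odd in $x_i$, odd in $x_j$ and even in the other variables. Let $\Lambda$ be the lowest eigenvalue of $-\Delta_\theta+q$ in $\mathcal C$, and let $\phi$ be a corresponding eigenfunction. Replacing $\phi$ by $|\phi|\sgn(x_ix_j)$, which has the same Rayleigh quotient, we may assume that $x_ix_j\phi\ge0$.

\smallskip
\noindent\textit{Step 1.} We claim that $\Lambda<\lambda(\beta)$. Differentiating \eqref{eq:AP}, we find
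$$
(-\Delta+q)\,\partial_{ij}B=-f''(B)\,\partial_iB\,\partial_jB\qquad\text{and}\qquad(-\Delta+q)(x_i\partial_jB)=-2\partial_{ij}B .
$$
The functions $\partial_{ij}B$ and $x_i\partial_jB$ are homogeneous of degree $\beta-2$ and $\beta$. We multiply the two equations by $\phi$ and integrate on the sphere. Since $f''<0$, we obtain
\begin{align}
\big(\Lambda-\lambda(\beta-2)\big)\int_{\partial B_1}\phi\,\partial_{ij}B&=\int_{\partial B_1}|f''(B)|\,\phi\,\partial_iB\,\partial_jB>0,\label{eq:first}\\
\big(\Lambda-\lambda(\beta)\big)\int_{\partial B_1}\phi\,x_i\partial_jB&=-2\int_{\partial B_1}\phi\,\partial_{ij}B.\label{eq:second}
\end{align}
Suppose that $\Lambda\ge\lambda(\beta)$. Then the left-hand side of \eqref{eq:second} is non-negative. Since $\lambda(\beta)>\lambda(\beta-2)$, its right-hand side is negative by \eqref{eq:first}. This proves the claim.

\smallskip
\noindent\textit{Step 2.} The function $v:=x_i\partial_jB-x_j\partial_iB$ belongs to $\mathcal C$ and to the kernel of $\mathcal Q_q$. Suppose that $v\not\equiv0$. By Step 1, $\phi$ and $v$ span a two-dimensional subspace of $\mathcal C$ on which $\mathcal Q_q\le0$. This subspace contains a non-trivial function orthogonal to $x_ix_j$. But the only spherical harmonics of degree at most three in $\mathcal C$ are the multiples of $x_ix_j$, so this contradicts \eqref{eq:count} with $k=4$.

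Hence $x_i\partial_jB=x_j\partial_iB$ for all $i,j$, and $B$ is radial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:positive}]
By the three lemmas $B=c|x|^\beta$, and \eqref{eq:AP} gives $c=c_0$.
\end{proof}

\begin{remark}\label{r:range}
The threshold $\beta=3$ is not optimal. For $\beta\le4$, the potential \eqref{eq:q} satisfies $q\ge\vartheta\,\sigma^{-5}\Delta(\sigma^5)$, with $\vartheta:=m(m-1)/20\in(0,1)$. The positive function $\sigma^5$ is the first eigenfunction of $-\Delta_\theta+\sigma^{-5}\Delta(\sigma^5)$, with eigenvalue $\lambda(5)$. Thus the function $\phi$ in Step 3 of Lemma \ref{l:even} satisfies
$$
\int_{\partial B_1}\big(|\nabla_\theta\phi|^2+q\phi^2\big)\ge\big((1-\vartheta)\lambda(3)+\vartheta\lambda(5)\big)\int_{\partial B_1}\phi^2\ge\lambda(3+2\vartheta)\int_{\partial B_1}\phi^2 .
$$
Lemma \ref{l:even} and Proposition \ref{p:positive} therefore hold whenever $\beta\le4$ and $\beta<3+2\vartheta$, in particular for $\gamma\le1.39$.
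\end{remark}

\section{The linearized problem}\label{s:linear}

From now on $\gamma\in\left(1,\frac43\right]$. In this section $b$ is a flat cone or a parabola cone.

\subsection{Jacobi fields}
We use the conventions $f'(0)=+\infty$ and $0\cdot\infty=0$. A function $v\in H^1_\loc(B_R)$ has \emph{finite energy} if $f'(b)v^2\in L^1_\loc(B_R)$. It is a \emph{Jacobi field} if, in addition, $\Delta v=f'(b)v$ in $B_R\cap\{b>0\}$.

The potential $f'(b)$ is a positive multiple of $\dist(x,\{b=0\})^{-2}$. Cutting off at distance $\eps$ from $\{b=0\}$ and letting $\eps\to0$, we see that every compactly supported function of finite energy is an admissible test function. In particular, Jacobi fields satisfy the Caccioppoli inequality.

For $b=b_\ell$ and $n=d-\ell$, we define $\mu_k$ by \eqref{eq:mu-k} and we set $\psi_0:=|y|^{\mu_0}$. We have $(\gamma-1)\lambda_n(\beta)=(\beta-2)(\beta+n-2)$ and $\lambda_n(2)<2(\beta+n-2)<\lambda_n(3)$. It follows that
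\begin{equation}\label{eq:order}
\beta-2<\mu_0<\mu_1=\beta-1<\mu_2<\beta<\mu_3\quad\text{if }n\ge2,\qquad\mu_0=\beta-1\quad\text{if }n=1 .
\end{equation}
The next lemma is close to the computations in \cite[Sections 6 and 7]{CT}. We include a short proof.

\begin{lemma}\label{l:spectrum}
There are homogeneous Jacobi fields $\Psi_j$, orthonormal in $L^2(B_1)$ and with degrees $0<\nu_1\le\nu_2\le\dots\to\infty$, such that every Jacobi field $v$ in $B_R$ satisfies
\begin{equation}\label{eq:expansion}
v=\sum_ja_j\Psi_j,\qquad\|v\|_r^2=\sum_ja_j^2r^{2\nu_j}\quad\text{for }r\le R.
\end{equation}
If $b$ is flat, there is only one degree $\nu_j\le\beta-1$, counted with multiplicity. If $b=b_\ell$, then:
\begin{itemize}
\item[(i)] the fields of degree at most $\beta-1$ span the space with basis $\psi_0,\partial_{y_1}b,\dots,\partial_{y_n}b$;
\item[(ii)] if $n\ge2$, the remaining fields of degree less than $\beta$ are spanned by $z_j\psi_0$ and $|y|^{\mu_2-2}H(y)$, $H\in\HH_2$, while if $n=1$ there are none;
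\item[(iii)] the fields of degree $\beta$ are spanned by $z_j\partial_{y_i}b$ if $n\ge2$, and by $z_j\partial_yb$ and $z_j\psi_0$ if $n=1$.
\end{itemize}
\end{lemma}

\begin{proof}
The form $\int_{\partial B_1}(|\nabla_\theta\phi|^2+f'(b)\phi^2)$ is closed and positive, and its domain is compactly embedded in $L^2(\partial B_1\cap\{b>0\})$. Let $\phi_j$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda(\nu_j)$, $\nu_j>0$, and let $\Psi_j$ be the normalization of $r^{\nu_j}\phi_j$. We test the equation for $v$ with $\eta(r)\phi_j(\theta)$. This shows that $\int_{\partial B_1}v(r\theta)\phi_j(\theta)$ is a linear combination of $r^{\nu_j}$ and $r^{2-d-\nu_j}$. The second power is excluded because $v\in H^1_\loc$, and \eqref{eq:expansion} follows.

We first consider fields that depend only on $y$. If $n\ge2$, then $f'(b)=(\gamma-1)\lambda_n(\beta)|y|^{-2}$, and the homogeneous ones are the functions $|y|^{\mu_k-k}H(y)$ with $H\in\HH_k$. If $n=1$ they are spanned by $y_+^{\beta-1}$ and $y_-^{\beta-1}$, and for the flat cone $cy_+^\beta$ by $y_+^{\beta-1}$. In all cases their degree is larger than $\beta-2$.

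Now let $v$ be any homogeneous Jacobi field. Using difference quotients and the Caccioppoli inequality, we see that $\partial_{z_j}v$ is a Jacobi field, whose degree is lower by one. Since all degrees are positive, $v$ is a polynomial in $z$, and its leading coefficients are Jacobi fields depending only on $y$. If the degree of $v$ is at most $\beta$, then $v$ must be affine in $z$, and all its coefficients are Jacobi fields. The conclusion follows from \eqref{eq:order}.
\end{proof}

We set $\Gamma(b):=\{\nu_j:j\ge1\}$. For $\mu\notin\Gamma(b)$, we denote by $\Pi_\mu$ the orthogonal projection of $L^2(B_1)$ onto the span of the $\Psi_j$ with $\nu_j<\mu$.

\subsection{A three-ball inequality}
Let $u,u'$ be solutions. We call \emph{variation} of $(u,u')$ any constant multiple of $u'-u$ and, when $u'=u$, any derivative $\partial_eu$.

If $v=u'-u$, the concavity of $f$ gives $v\Delta v\ge f'(\max\{u,u'\})v^2$. Hence
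\begin{equation}\label{eq:cacc}
\int\Big(|\nabla(\eta v)|^2+f'(\max\{u,u'\})\eta^2v^2\Big)\le\int v^2|\nabla\eta|^2\qquad\text{for every }\eta\in C_c^\infty .
\end{equation}
By Fatou's lemma applied to difference quotients, \eqref{eq:cacc} holds for every variation.

\begin{lemma}\label{l:compact}
Let $u_k,u_k'\to b$ in $B_R$, and let $v_k$ be variations of $(u_k,u'_k)$ which are bounded in $L^2_\loc(B_R)$. Then a subsequence converges to a Jacobi field, strongly in $L^2_\loc(B_R)$ and weakly in $H^1_\loc(B_R)$.
\end{lemma}

\begin{proof}
The convergence follows from \eqref{eq:cacc}, and the limit has finite energy by Fatou's lemma. On compact subsets of $B_R\cap\{b>0\}$ we have $\Delta v_k=q_kv_k$, with $q_k\to f'(b)$ uniformly.
\end{proof}

We say that $v$ is \emph{$\mu$-slow at scale $r$} if $\|v\|_{2r}\le2^\mu\|v\|_r$. We say that $u$ is \emph{$\delta$-close to $b$} if $\|u-b\|_{L^\infty(B_4)}\le\delta$.

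\begin{lemma}\label{l:three}
For every $\mu\in\R\setminus\Gamma(b)$ there are $\delta,C>0$ such that the following holds. Let $u,u'$ be solutions in $B_4$ which are $\delta$-close to $b$, and let $v$ be a variation of $(u,u')$.
\begin{itemize}
\item[(i)] If $v$ is $\mu$-slow at scale $2$, then it is $\mu$-slow at scale $1$.
\item[(ii)] If $v$ is $\mu$-slow at scale $1$, then $\|v\|_1\le C\|\Pi_\mu v\|_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that (i) fails along a sequence $\delta_k\to0$, and normalize $\|v_k\|_2=1$. Lemma \ref{l:compact} gives a Jacobi field $v$ with $\|v\|_2=1$, $\|v\|_4\le2^\mu$ and $\|v\|_1\le2^{-\mu}$. By \eqref{eq:expansion},
$$
0\ge4^{-\mu}\|v\|_4^2+4^\mu\|v\|_1^2-2\|v\|_2^2=\sum_ja_j^2\,4^{\nu_j}\big(2^{\nu_j-\mu}-2^{\mu-\nu_j}\big)^2>0,
$$
which is absurd. If (ii) fails along sequences $\delta_k\to0$ and $C_k\to\infty$, we find in the same way a Jacobi field with $\|v\|_1=1$, $\|v\|_2\le2^\mu$ and $\Pi_\mu v=0$. This contradicts \eqref{eq:expansion}.
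\end{proof}

The constant $\delta$ does not change when $b$ is rotated. We draw two consequences for global solutions.

\begin{corollary}\label{c:unique}
Let $\mu$ and $\delta$ be as in Lemma \ref{l:three}. Let $u,u'$ be global solutions such that $u_R$ and $u'_R$ are $\delta$-close to $b$ for every $R\ge1$. If $\|u'-u\|_R=o(R^\mu)$ as $R\to\infty$ and $\Pi_\mu(u'-u)=0$, then $u=u'$.
\end{corollary}

\begin{proof}
Let $v:=u'-u$. If $v$ were not $\mu$-slow at some scale $R\ge1$, then by Lemma \ref{l:three} (i) it would not be $\mu$-slow at any of the scales $2^jR$, against the growth assumption. So $v$ is $\mu$-slow at every scale $R\ge1$. Lemma \ref{l:three} (ii) gives $\|v\|_1=0$, and then $\|v\|_{2^j}=0$ for every $j$.
\end{proof}

\begin{corollary}\label{c:degree}
Let $u,u'$ be global solutions. Suppose that, for every $\delta>0$ and all large $R$, both $u_R$ and $u'_R$ are $\delta$-close to one and the same rotation of $b$, which may depend on $R$. Then, for every variation $v\not\equiv0$ of $(u,u')$, there is $\kappa(v)\in\Gamma(b)$ such that
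\begin{equation}\label{eq:kappa}
\frac{\|v\|_{2R}}{\|v\|_R}\to2^{\kappa(v)}\qquad\text{and}\qquad\|v\|_R=R^{\kappa(v)+o(1)}\qquad\text{as }R\to\infty .
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] if $\mu\notin\Gamma(b)$ and $\mu>\kappa(v)$, then $v$ is $\mu$-slow at every scale $R\ge R_0$, where $R_0$ depends only on $\mu$, $u$ and $u'$;
\item[(ii)] if $R_k\to\infty$ and $u_{R_k}\to b$, then a subsequence of $v(R_k\,\cdot)/\|v\|_{R_k}$ converges in $L^2_\loc(\R^d)$ to a non-trivial Jacobi field, homogeneous of degree $\kappa(v)$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\kappa:=\limsup_{R\to\infty}\log\|v\|_R/\log R$, which belongs to $[-d/2,\beta]$ by \eqref{eq:harnack}. For $\mu\notin\Gamma(b)$, choose $R_0(\mu)$ such that Lemma \ref{l:three} applies at every scale $R\ge R_0(\mu)$. Iterating that lemma outwards and inwards, we get two facts.
\begin{itemize}
\item[(a)] If $v$ is not $\mu$-slow at some scale larger than or equal to $R_0(\mu)$, then $\|v\|_R\ge cR^\mu$ for all large $R$.
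\item[(b)] If $v$ is $\mu$-slow at a scale $R\ge R_0(\mu)$, then $\|v\|_R\le CR^\mu$, with $C$ independent of $R$.
\end{itemize}
Fact (a) gives (i). Now let $\mu<\mu'<\kappa$ be outside $\Gamma(b)$. By (b), $v$ is not $\mu'$-slow at some large scale, so $\|v\|_R\ge cR^{\mu'}$ by (a). By (b) again, $v$ is not $\mu$-slow at any sufficiently large scale. This proves \eqref{eq:kappa}.

By \eqref{eq:kappa} and Lemma \ref{l:compact}, a subsequence of the functions in (ii) converges to a Jacobi field $w$, with $\|w\|_1=1$ and $\|w\|_{2r}=2^\kappa\|w\|_r$ for every $r>0$. By \eqref{eq:expansion}, $w$ is $\kappa$-homogeneous. Since a sequence as in (ii) always exists after a rotation, we also get $\kappa\in\Gamma(b)$.
\end{proof}

\subsection{Directional monotonicity}

\begin{lemma}\label{l:monotone}
Let $u_k\to u$ be solutions in $B_3$, and let $e_k\in\R^d$. Suppose that $\partial_{e_k}u_k\to v$ in $L^2(B_2)$, where $v\ge0$, and $v>0$ almost everywhere in $\{u>0\}$. Then there is $C>0$ such that, for large $k$,
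$$
|\nabla u_k|\le C\partial_{e_k}u_k\qquad\text{in }B_{1/2}.
$$
\end{lemma}

\begin{proof}
Given $\eps_0>0$, by dominated convergence we can choose $C$ such that the positive part of $u+|\nabla u|-Cv$ has norm less than $\eps_0$ in $L^2(B_2)$. For a unit vector $e$, we set
$$h:=u_k+\partial_eu_k-C\partial_{e_k}u_k.$$
Then $\|h_+\|_{L^2(B_2)}\le\eps_0$ for large $k$, uniformly in $e$. Since $\nabla u_k=0$ on $\{u_k=0\}$, we have $u_k>0$ in $\{h>0\}$. In this set, the concavity of $f$ gives
$$
\Delta h=f(u_k)+f'(u_k)(h-u_k)\ge f(h).
$$
In particular $h_+$ is subharmonic, so $h\le c_02^{-\beta}$ in $B_1$ if $\eps_0$ is small. For $x_0\in B_{1/2}$, we compare $h$ with $b_0(\cdot-x_0)$ in $B_{1/2}(x_0)$, and we get $h(x_0)\le0$.
\end{proof}

\section{Global solutions asymptotic to a parabola cone}\label{s:global}

In this section and the next we use Theorem \ref{t:cones} (i), which follows at once from Propositions \ref{p:convex} and \ref{p:positive} (see Section \ref{s:final}).

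\subsection{The blow-down of an irreducible solution}

\begin{proposition}\label{p:blowdown}
Let $d\ge2$ and let $u$ be an irreducible global solution. After a rotation, either $u_R\to b_0$, or $u_R\to b_1$ and $\partial_zu\ge0$.
\end{proposition}

\begin{proof}
The blow-downs of $u$ form a connected set of cones. By Theorem \ref{t:cones}, the cones form finitely many compact orbits under rotations. Thus all the blow-downs are rotations of a single cone $b$, and Corollary \ref{c:degree} applies to the derivatives of $u$. We fix $R_k\to\infty$ such that $u_{R_k}\to b$.

Since $u_R$ is bounded in $C^1(B_1)$ for $R\ge1$, we have $\kappa(\partial_eu)\le\beta-1$ for every $e\neq0$. Choose $\mu>\beta-1$ such that $(\beta-1,\mu]\cap\Gamma(b)=\emptyset$. By Corollary \ref{c:degree} (i), for large $k$ every function $\partial_eu_{R_k}$ is $\mu$-slow at all scales $r\ge1$.

These functions form a space of dimension $d$, in which we choose a basis that is orthonormal in $L^2(B_1)$. By Lemma \ref{l:compact}, along a subsequence the bases converge to $d$ orthonormal Jacobi fields $w$, each satisfying $\|w\|_r\le Cr^\mu$ for $r\ge1$. By \eqref{eq:expansion}, they lie in the span of the fields of degree at most $\beta-1$. Lemma \ref{l:spectrum} then shows that $b$ is not flat, and that $b$ is a rotation of $b_\ell$ with $d\le d-\ell+1$.

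If $\ell=0$, then $u_R\to b_0$, since $b_0$ is radial. If $\ell=1$, the limit fields span the whole space in Lemma \ref{l:spectrum} (i). So there are $e_k\neq0$ such that $\partial_{e_k}u_{R_k}\to\psi_0$ in $L^2(B_2)$. By Lemma \ref{l:monotone}, $\partial_{e_k}u\ge0$ in $B_{R_k/2}$. Hence $\partial_eu\ge0$ in $\R^d$, where $e$ is a limit point of $e_k/|e_k|$. Every blow-down is then non-decreasing in the direction $e$, and so it vanishes at $-e$. Its axis is therefore $\R e$, which determines it uniquely.
\end{proof}

\subsection{Polynomial convergence at infinity}
In the rest of this section, either $b=b_0$ and $d\ge2$, or $b=b_1$ and $d\ge3$. We fix $\mu<\beta$ such that $[\mu,\beta)\cap\Gamma(b)=\emptyset$, and we take the corresponding $\delta$ from Lemma \ref{l:three}. By Lemma \ref{l:spectrum}, $\Pi_\mu$ is the projection $\Pi$ onto $\VV_b$.

\begin{lemma}\label{l:rate}
If $u$ is a global solution and $u_R\to b$, then $\|u-b\|_R=o(R^\mu)$.
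\end{lemma}

\begin{proof}
We may assume that $v:=u-b\not\equiv0$. Since $\kappa(v)\le\beta$, we only have to exclude that $\kappa(v)=\beta$. If $b=b_0$, this follows from $\beta\notin\Gamma(b)$.

Let $b=b_1$. Then $\partial_zv=\partial_zu$ does not change sign. Indeed, if $u$ is irreducible this follows from Proposition \ref{p:blowdown}, and otherwise $u$ is invariant in some direction, which must be the axis of $b$. If $\kappa(v)=\beta$, then by Lemma \ref{l:spectrum} (iii) the limit in Corollary \ref{c:degree} (ii) has the form $z\,\xi\cdot\nabla_yb$, with $\xi\ne0$. Its derivative in $z$ changes sign, which is a contradiction.
\end{proof}

\subsection{Construction of the solutions $U_\psi$}

\begin{proposition}\label{p:construction}
There is $\eps>0$ such that, for every $\psi\in\VV_b$ with $\|\psi\|_1\le\eps$, some global solution satisfies \eqref{eq:chart}.
\end{proposition}

\begin{proof}
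For $\phi\in\VV_b$ we write $|\phi|:=\|\phi\|_1$. Let $u^\phi$ be the solution in $B_8$ with boundary datum $(b+\phi)_+$, and set $v^\phi:=u^\phi-b$. By the comparison principle, $u^\phi$ depends continuously on $\phi$, and $\|v^\phi\|_{L^\infty(B_8)}\le C|\phi|$.

\smallskip
\noindent\textit{Step 1.} We claim that $v^\phi=\phi+o(|\phi|)$ in $L^2(B_4)$. Let $\phi_k\to0$, with $\phi_k/|\phi_k|\to\phi$. By Lemma \ref{l:compact}, a subsequence of $v^{\phi_k}/|\phi_k|$ converges to a bounded Jacobi field $w$ in $B_8$. Near a point of $\partial B_8\cap\{b>0\}$, these functions have uniformly bounded Laplacian and equicontinuous boundary values. Hence $w-\phi$ tends to zero at such points. By dominated convergence, $\int_{\partial B_r}(w-\phi)^2\to0$ as $r\to8$, and \eqref{eq:expansion} gives $w=\phi$.

For $r\in(0,1]$, we set
$$
\Phi_r(\phi):=\Pi(u^\phi_r-b),\qquad N_r(\phi):=\|u^\phi_r-b\|_1,\qquad D_r(\phi):=\max_{s\in[r,1]}\|u^\phi_s-b\|_{L^\infty(B_4)}.
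$$
All the degrees occurring in $\VV_b$ are less than $\mu$. By the claim, we can therefore fix $\eps_1>0$ such that, for $|\phi|\le\eps_1$,
\begin{equation}\label{eq:start}
D_1(\phi)<\delta,\qquad|\Phi_1(\phi)-\phi|\le\tfrac12|\phi|,\qquad v^\phi\text{ is $\mu$-slow at every scale in }\left[\tfrac12,1\right].
\end{equation}

\noindent\textit{Step 2.} Suppose that $|\phi|\le\eps_1$ and $D_r(\phi)\le\delta$. We show that
\begin{equation}\label{eq:lower}
|\Phi_r(\phi)|\ge c\max\{|\phi|,D_r(\phi)\},
\end{equation}
where $c>0$ does not depend on $r$ or $\phi$.

By \eqref{eq:start} and Lemma \ref{l:three} (i), $v^\phi$ is $\mu$-slow at every scale in $[r,1]$. Since $N_s=s^{-\beta}\|v^\phi\|_s$ and $\mu<\beta$, it follows that $N_s\le CN_r$ for $s\in[r,1]$. In particular $|\phi|\le2N_1\le CN_r$.

Next we bound $\|u^\phi_s-b\|_{L^\infty(B_4)}$. For $s\le\frac15$ it is at most $CN_{5s}$, because $|v^\phi|$ is subharmonic, and for $s\ge\frac15$ it is at most $C|\phi|$. Hence $D_r\le CN_r$. Finally, $N_r\le C|\Phi_r|$ by Lemma \ref{l:three} (ii), and \eqref{eq:lower} follows.

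\smallskip
\noindent\textit{Step 3.} The set
$$\mathcal O:=\{(\phi,r):\ |\phi|<\eps_1,\ D_r(\phi)<\delta\}$$
is relatively open in $\VV_b\times(0,1]$. By \eqref{eq:lower}, there is $\eps\in(0,\eps_1/2)$ such that $|\Phi_r(\phi)|>\eps$ on its relative boundary. Let $|\psi|\le\eps$. By homotopy invariance, the Brouwer degree $\deg(\Phi_r,\mathcal O_r,\psi)$ on the slice $\mathcal O_r$ does not depend on $r$. It equals $1$ for $r=1$, by \eqref{eq:start}. So for every $r$ there is $\phi(r)\in\mathcal O_r$ with $\Phi_r(\phi(r))=\psi$.

Along a sequence $r\to0$, the functions $u^{\phi(r)}_r$ converge to a global solution $u$ with $\Pi(u-b)=\psi$. For every $R\ge1$, $u_R$ is $\delta$-close to $b$ and $u-b$ is $\mu$-slow at scale $R$. Thus $\|u-b\|_R\le CR^\mu$, and $u_R\to b$.
\end{proof}

\subsection{The contact set of a monotone solution}
The last lemma of this section holds also for $d=2$.

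\begin{lemma}\label{l:graph}
Let $d\ge2$ and let $u$ be a global solution, even in each $y_i$, with $u_R\to b_1$, $\partial_zu\ge0$ and $\partial_zu\not\equiv0$. Then $\{u=0\}=\{z\le\varphi(y)\}$ for a smooth concave function $\varphi:\R^{d-1}\to\R$.
\end{lemma}

\begin{proof}
Let $\tau_R:=\|\partial_zu_R\|_1$. The function $\partial_zu$ is non-negative and even in each $y_i$, and $\kappa(\partial_zu)\le\beta-1$. By Corollary \ref{c:degree} and Lemma \ref{l:spectrum} (i), $\partial_zu_R/\tau_R$ converges in $L^2_\loc$ to a positive multiple of $\psi_0$, and $\kappa(\partial_zu)=\mu_0$. In particular, by \eqref{eq:order},
$$R\tau_R=R^{\mu_0+2-\beta+o(1)}\to\infty.$$
By Lemma \ref{l:monotone}, along a sequence $R\to\infty$ we have
\begin{equation}\label{eq:cone}
\tau_R|\nabla u|\le C\partial_zu\qquad\text{in }B_{R/2}.
\end{equation}
It follows that $u\le u(0)$ in the ball of center $(0,-R/4)$ and radius $cR\tau_R$. By \eqref{eq:nondeg}, for large $R$ the function $u$ vanishes in the concentric ball of half the radius.

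Thus every vertical line meets $\{u=0\}$, and $u$ is convex by Proposition \ref{p:convex}. No vertical line is contained in $\{u=0\}$, since otherwise the convex function $u$ would not depend on $z$. So $\{u=0\}$ is the subgraph of a finite concave function $\varphi$. No parabola cone satisfies an inequality of the form \eqref{eq:cone}. Hence the blow-ups at every free boundary point are flat, and $\varphi$ is smooth.
\end{proof}

\section{The planar parabolic solution}\label{s:planar}

In this section $d=2$ and $b=b_1=c_1|y|^\beta$, so that $\psi_0=|y|^{\beta-1}$.

\begin{proposition}\label{p:planar}
There is an irreducible global solution $U_\ast$ with blow-down $b$, which is even in $y$ and non-decreasing in $z$. Every irreducible global solution with blow-down $b$ coincides with $U_\ast$ after a rigid motion and a rescaling.
\end{proposition}

\subsection{Existence}
We work in the strip $\{|y|<1\}$. The comparison principle holds there for bounded solutions, because it holds for bounded subharmonic functions. For a constant boundary datum $a>0$, the bounded solution is an even function of $y$. It equals $b$ if $a=c_1$, it has the form $c_1(|y|-s)_+^\beta$ with $s>0$ if $a<c_1$, and it is positive if $a>c_1$.

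For $\eps>0$, let $u^\eps$ be the bounded solution with
$$u^\eps(\pm1,z)=c_1\left(1+\tfrac12\tanh(\eps z)\right),$$
which is obtained by exhausting the strip with rectangles. By comparison, it is even in $y$ and non-decreasing in $z$. As $z\to\pm\infty$, it converges to the solutions with constant data $\frac32c_1$ and $\frac12c_1$. Hence $u^\eps>0$ for large $z$, while $u^\eps(0,z)=0$ for very negative $z$, by \eqref{eq:nondeg}. After a translation in $z$, we may assume that the origin is a free boundary point of $u^\eps$.

Any limit of $u^\eps$ as $\eps\to0$ has a constant boundary datum and, by \eqref{eq:nondeg}, has the origin as a free boundary point. Therefore $u^\eps\to b$.

The set $\{u^\eps>0\}$ is connected, so $\partial_zu^\eps>0$ in it by the strong maximum principle. We apply Lemma \ref{l:monotone} to the constant sequence $u^\eps_{1/3}$, and we find that $|\nabla u^\eps|\le C_\eps\partial_zu^\eps$ near the origin. The blow-ups of $u^\eps$ at the origin are therefore flat. By symmetry and monotonicity, they all equal $b_{\rm flat}:=c_1z_+^\beta$.

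By continuity, for small $\eps$ there is $r_\eps\in(0,\frac12)$ such that
$$
\|u^\eps_{r_\eps}-b\|_{L^\infty(B_1)}=\tfrac12\|b_{\rm flat}-b\|_{L^\infty(B_1)},
$$
and necessarily $r_\eps\to0$. By \eqref{eq:harnack}, a subsequence of $u^\eps_{r_\eps}$ converges to a global solution $U_\ast$. It is even in $y$, non-decreasing in $z$, different from $b$ and from $b_{\rm flat}$, and the origin is one of its free boundary points.

If $U_\ast$ were one-dimensional, by symmetry it would depend only on $y$ or only on $z$. The first integral would then give $U_\ast=b$ or $U_\ast=b_{\rm flat}$. Hence $U_\ast$ is irreducible. Since it is monotone in $z$, Proposition \ref{p:blowdown} shows that its blow-down is $b$.

\subsection{Uniqueness}
Let $u$ be irreducible, with $u_R\to b$. By Proposition \ref{p:blowdown}, we may assume that $\partial_zu\ge0$. We fix $\mu>\beta$ with $(\beta,\mu]\cap\Gamma(b)=\emptyset$. By Lemma \ref{l:spectrum}, the range of $\Pi_\mu$ has the orthogonal basis
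\begin{equation}\label{eq:basis}
z\psi_0,\qquad\psi_0,\qquad\partial_yb,\qquad z\partial_yb .
\end{equation}

\noindent\textit{Step 1: expansion at infinity.}
Let $\xi(R)$ and $\eta(R)$ be the coefficients of $z\psi_0$ and $z\partial_yb$ in $\Pi_\mu(u_R-b)$. They are continuous in $R$ and tend to zero. We claim that, as $R\to\infty$,
\begin{equation}\label{eq:planar-exp}
\xi(R)>0,\qquad|\eta(R)|\le C\xi(R),\qquad u_R=b+\xi(R)z\psi_0+\eta(R)z\partial_yb+o(\xi(R))\quad\text{in }L^2(B_3).
\end{equation}
Indeed, $\kappa(\partial_zu)\ge\min\Gamma(b)=\beta-1$. Since $\partial_zu=\partial_z(u-b)$, the inequality \eqref{eq:cacc} gives $\kappa(u-b)\ge\beta$, and so $\kappa(u-b)=\beta$. By Corollary \ref{c:degree} (ii), every limit of $(u_R-b)/\|u_R-b\|_1$ has the form $z(a\psi_0+a'\partial_yb)$ and has norm one. It is non-decreasing in $z$, so that $|a'|\le Ca$ and $a\ge c>0$. This proves \eqref{eq:planar-exp}.

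\smallskip
\noindent\textit{Step 2: matching.}
Let $u'$ be a second solution of the same kind, with coefficients $\xi'$ and $\eta'$. We take $R'$ large and set $\eps:=\xi'(R')$. Since $\xi$ is continuous, eventually positive and tends to zero, there is an interval $[R_1,R_2]$ such that
$$
\xi(R_1)=2\eps,\qquad\xi(R_2)=\tfrac\eps2,\qquad\tfrac\eps2\le\xi\le2\eps\quad\text{in }[R_1,R_2],
$$
and $R_1\to\infty$ as $R'\to\infty$. For a constant $M$ to be chosen, consider the parameters
$$(R,t,s,\omega)\in K:=[R_1,R_2]\times[-1,1]\times[-M,M]\times[-M,M]$$
and the rigid motion
$$
T(y,z):=\big(y\cos(\eps\omega)+z\sin(\eps\omega)+\eps s,\ -y\sin(\eps\omega)+z\cos(\eps\omega)+t\big).
$$
In $B_1$ we have $b\circ T=b+\eps(s+\omega z)\partial_yb+O(\eps^2)$. By \eqref{eq:planar-exp}, the coordinates of $\Pi_\mu(u_R\circ T-u'_{R'})$ in the basis \eqref{eq:basis} are
$$
\xi(R)-\eps,\qquad\xi(R)\,t,\qquad\eps s+\eta(R)\,t,\qquad\eps\omega+\eta(R)-\eta'(R'),
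$$
up to errors that are $o(\eps)$ uniformly in $K$.

We choose first $M$ and then $R'$ large. For each $i$, the $i$-th coordinate then has opposite signs on the two faces of $K$ where the $i$-th parameter is extremal. By the Poincar\'e-Miranda theorem, there is a point of $K$ at which $\Pi_\mu(u_R\circ T-u'_{R'})=0$.

Since $b$ does not depend on $z$, for large $R'$ the solutions $u_R\circ T$ and $u'_{R'}$ satisfy the closeness assumption of Corollary \ref{c:unique}. They also satisfy its growth assumption, because $\mu>\beta$. Therefore $u_R\circ T=u'_{R'}$. Taking $u'=U_\ast$, we conclude the proof of Proposition \ref{p:planar}.\qed

\section{Proof of the main results}\label{s:final}

\begin{proof}[Proof of Theorem \ref{t:cones}]
Let $b$ be a cone that is not flat, which is automatic in case (ii). By Proposition \ref{p:convex}, we can write $b(y,z)=B(y)$, with $B>0$ in $\R^n\setminus\{0\}$, and $B$ is even if $b$ is. If $n\ge2$, we apply Proposition \ref{p:positive} in $\R^n$. If $n=1$, the equation determines $B$ on each half-line, and $B=c_{d-1}|y|^\beta$.
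\end{proof}

\begin{proof}[Proof of Corollary \ref{c:singular}]
The expansion follows from Theorem \ref{t:cones} and Proposition \ref{p:CT}. We show that it is locally uniform on $\Sigma_\ell(u)$. For $x\in\Sigma_\ell(u)$, let $b^x$ be the blow-up at $x$, and set $v^x:=u(x+\cdot)-b^x$. We fix $\mu\in(\beta,\beta+\alpha_0)\setminus\Gamma(b_\ell)$ and take $\delta$ from Lemma \ref{l:three}. If $u_{x,s}$ is $\delta$-close to $b^x$ for every $s\le r$, then
\begin{equation}\label{eq:fast}
\|v^x\|_{2r}\ge2^\mu\|v^x\|_r .
\end{equation}
Otherwise Lemma \ref{l:three} (i) would give $\|v^x\|_{2^{-j}r}\ge2^{-j\mu}\|v^x\|_r>0$ for every $j$, against Proposition \ref{p:CT}.

Fix $x_0\in\Sigma_\ell(u)$. We claim that there is $r_0>0$ such that $u_{x,r}$ is $\delta$-close to $b^x$ for all $r\le r_0$ and all $x\in\Sigma_\ell(u)\cap B_{r_0}(x_0)$. If not, there are points $x_k\to x_0$ in $\Sigma_\ell(u)$ for which the smallest radius $r_k$ with $\|u_{x_k,r_k}-b^{x_k}\|_{L^\infty(B_4)}=\delta$ tends to zero. Along a subsequence, $u_{x_k,r_k}\to U$ and $b^{x_k}\to b\ne U$. For fixed $R>0$ and small fixed $r>0$, the monotonicity formula gives, for large $k$,
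$$W(b_\ell)\le W(u_{x_k,Rr_k})\le W(u_{x_k,r}).$$
Letting $k\to\infty$ and then $r\to0$, we obtain $W(U_R)=W(b_\ell)$ for every $R$. Hence $U-b$ is $\beta$-homogeneous. But \eqref{eq:fast} gives $\|U-b\|_2\ge2^\mu\|U-b\|_1$, which is a contradiction.

By the claim, \eqref{eq:fast} and the subharmonicity of $|v^x|$, we have $|v^x|\le Cr^\mu$ in $B_r$ for small $r$, uniformly for $x\in\Sigma_\ell(u)$ near $x_0$. Take two such points $x,x'$ and set $r:=|x-x'|$. Comparing the two expansions on $(x'+S_{x'})\cap B_r(x')$, we find, with $\alpha:=(\mu-\beta)/\beta$,
$$
\dist(x'-x,S_x)\le Cr^{1+\alpha}\qquad\text{and}\qquad\sup_{e\in S_{x'}\cap B_1}\dist(e,S_x)\le Cr^\alpha .
$$
Thus, near $x_0$, the set $\Sigma_\ell(u)$ is a graph over a subset of $S_{x_0}$, and this graph satisfies the hypotheses of Whitney's extension theorem in the class $C^{1,\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:existence}]
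Existence is Proposition \ref{p:construction}. Uniqueness follows from Lemma \ref{l:rate} and Corollary \ref{c:unique}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
By Proposition \ref{p:blowdown}, we may assume that $u_R\to b$, where either $b=b_0$, or $b=b_1$ and $\partial_zu\ge0$. If $d=2$ and $b=b_1$, then (iii) holds by Proposition \ref{p:planar} and Lemma \ref{l:graph}. In the remaining cases Theorem \ref{t:existence} applies.

We first choose the center. For $\xi\in\R^n\times\{0\}$, we write the component of $\Pi(u_R(\cdot+\xi)-b)$ along the functions $\partial_{y_i}b$ as $F_R(\xi)\cdot\nabla_yb$. As $R\to\infty$, the maps $F_R$ converge locally uniformly to a map $F$ with $F(\xi)=\xi+o(|\xi|)$. Hence, for small $r>0$ and large $R$, we have $F_R(\xi)\cdot\xi>0$ when $|\xi|=r$. So $F_R$ vanishes at some $\xi$ with $|\xi|<r$.

We replace $u$ by $u_R(\cdot+\xi)$. If $r$ is small and $R$ is large, then $u$ satisfies \eqref{eq:chart} with $\|\psi\|_1\le\eps$, so that $u=U_\psi$. Moreover, $\psi$ has no component along the functions $\partial_{y_i}b$. After a rotation in the $y$-variables, the harmonic quadratic polynomial appearing in $\psi$ is diagonal. This gives the expressions for $\psi$ in (i) and (ii), for some $\tau\in\R$.

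The reflections $y_i\mapsto-y_i$ preserve $b$ and $\psi$, and they commute with $\Pi$. By the uniqueness in Theorem \ref{t:existence}, they also preserve $u$. If $b=b_0$, then $u\to+\infty$ at infinity because $u_R\to b_0$, and (i) is proved.

If $b=b_1$, then $\tau$ is a positive multiple of $\int_{B_1}z\psi_0u$, so $\tau\ge0$ by monotonicity. If $\tau=0$, the reflection argument shows that $u$ is even in $z$. Being monotone, $u$ would then be independent of $z$, which is excluded. Hence $\tau>0$, and the description of the contact set follows from Lemma \ref{l:graph}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} H.~W. Alt and D. Phillips. A free boundary problem for semilinear elliptic equations. \emph{J. Reine Angew. Math.}, 368:63--107, 1986.

\bibitem{BVV} M.-F. Bidaut-V\'eron and L. V\'eron. Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations. \emph{Invent. Math.}, 106:489--539, 1991.

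\bibitem{Bon} L.~P. Bonorino. Regularity of the free boundary for some elliptic and parabolic problems. I, II. \emph{Comm. Partial Differential Equations}, 26, 2001.

\bibitem{BBLT} L.~P. Bonorino, E.~H.~M. Brietzke, J.~P. Lukaszczyk, and C.~A. Taschetto. Properties of the period function for some Hamiltonian systems and homogeneous solutions of a semilinear elliptic equation. \emph{J. Differential Equations}, 214:156--175, 2005.

\bibitem{Caf} L.~A. Caffarelli. The obstacle problem revisited. \emph{J. Fourier Anal. Appl.}, 4:383--402, 1998.

\bibitem{CFR} L.~A. Caffarelli, A. Farah, and D. Restrepo. On the Grad-Mercier equation and semilinear free boundary problems. arXiv:2504.12548, 2025.

\bibitem{CT} M. Carducci and G. Tortone. Uniqueness of the blow-up for some Alt-Phillips cones. arXiv:2606.17015, 2026.

\bibitem{Chan} C.~C. Chan. Complete minimal hypersurfaces with prescribed asymptotics at infinity. \emph{J. Reine Angew. Math.}, 483:163--181, 1997.

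\bibitem{DS} D. De Silva and O. Savin. On certain degenerate one-phase free boundary problems. \emph{SIAM J. Math. Anal.}, 53:649--680, 2021.

\bibitem{Dive} P. Dive. Attraction des ellipso\"ides homog\`enes et r\'eciproques d'un th\'eor\`eme de Newton. \emph{Bull. Soc. Math. France}, 59:128--140, 1931.

\bibitem{EFW} S. Eberle, A. Figalli, and G.~S. Weiss. Complete classification of global solutions to the obstacle problem. \emph{Ann. of Math. (2)}, 201:167--224, 2025.

\bibitem{ESW} S. Eberle, H. Shahgholian, and G.~S. Weiss. On global solutions of the obstacle problem. \emph{Duke Math. J.}, 172:2149--2193, 2023.

\bibitem{FR} X. Fern\'andez-Real. Classification of blow-ups for the Alt-Phillips problem in three dimensions. arXiv:2606.00538, 2026.

\bibitem{FS} A. Figalli and J. Serra. On the fine structure of the free boundary for the classical obstacle problem. \emph{Invent. Math.}, 215:311--366, 2019.

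\bibitem{Per} O. Perdomo. Low index minimal hypersurfaces of spheres. \emph{Asian J. Math.}, 5:741--749, 2001.

\bibitem{RR} D. Restrepo and X. Ros-Oton. $C^\infty$ regularity in semilinear free boundary problems. arXiv:2407.20426, 2024.

\bibitem{Sakai} M. Sakai. Null quadrature domains. \emph{J. Analyse Math.}, 40:144--154, 1981.

\bibitem{SY} O. Savin and H. Yu. Concentration of cones in the Alt-Phillips problem. \emph{Arch. Ration. Mech. Anal.}, 250:35, 2026.

\bibitem{Sim} L. Simon. Isolated singularities of extrema of geometric variational problems. In \emph{Harmonic Mappings and Minimal Immersions}, Lecture Notes in Math. 1161, pages 206--277. Springer, 1985.

\bibitem{Weiss} G.~S. Weiss. Partial regularity for weak solutions of an elliptic free boundary problem. \emph{Comm. Partial Differential Equations}, 23:439--455, 1998.

\bibitem{WY} Y. Wu and H. Yu. On the fully nonlinear Alt-Phillips equation. \emph{Int. Math. Res. Not. IMRN}, 2022(11):8540--8570, 2022.

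\end{thebibliography}

\end{document}
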